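\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Conj}[subsubsection]{Conjecture}
\theoremstyle{remark}
\newtheorem{Rq}[subsubsection]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\cB}{\mathcal B}\nc{\cE}{\mathcal E}\nc{\cF}{\mathcal F}\nc{\cI}{\mathcal I}
\nc{\cK}{\mathcal K}\nc{\cN}{\mathcal N}\nc{\cO}{\mathcal O}\nc{\cV}{\mathcal V}
\nc{\cY}{\mathcal Y}\nc{\cH}{\mathcal H}
\nc{\CC}{\mathbb C}\nc{\FF}{\mathbb F}\nc{\NN}{\mathbb N}\nc{\ZZ}{\mathbb Z}
\nc{\Gm}{\mathbb G_m}\nc{\Qlb}{\overline{\mathbb Q}_\ell}
\nc{\Gd}{{\check G}}\nc{\Td}{{\check T}}\nc{\gd}{\check{\mathfrak g}}
\nc{\frb}{\mathfrak b}
\nc{\bS}{\mathbf S}\nc{\bM}{\mathbf M}\nc{\bv}{\mathbf v}\nc{\bq}{\mathbf q}
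\nc{\Bun}{\on{Bun}}\nc{\Gr}{\on{Gr}}\nc{\Hk}{\on{Hk}}\nc{\Shv}{\on{Shv}}
\nc{\Hom}{\on{Hom}}\nc{\Ext}{\on{Ext}}\nc{\Tor}{\on{Tor}}\nc{\Sym}{\on{Sym}}
\nc{\Ind}{\on{Ind}}\nc{\Mod}{\on{Mod}}\nc{\Eis}{\on{Eis}}\nc{\SL}{\on{SL}}
\nc{\Tr}{\on{Tr}}\nc{\Fr}{\on{Fr}}\nc{\Kos}{\on{Kos}}
\nc{\RG}{\mathrm R\Gamma}\nc{\HH}{\mathrm H}
\nc{\VGm}{V|_{\Gm}}\nc{\ot}{\otimes}
\nc{\coef}[1]{\{#1\}_0}

\title[Unipotent Automorphic Sheaves]{Unipotent Automorphic Sheaves, Slodowy Slices, and Residues of Geometric Eisenstein Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

To each distinguished $\SL_2$ in the Langlands dual of a semisimple group $G$ we attach an unbounded complex on the affine Grassmannian. We show that its costalks recede to degree $-\infty$ at a linear rate, so that convolution with it preserves constructibility. We also show that this convolution commutes with the Hecke functors over the whole curve.

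On Eisenstein sheaves, this convolution acts as a residue. For every $G$, every curve in any characteristic $p>0$, and every distinguished unipotent Arthur parameter, it produces a nonzero Hecke eigensheaf which is bounded above and has constructible cohomology. This proves the existence part of the geometric Arthur conjecture stated by L.~Ye. The centralizer of the parameter acts on the eigensheaf, and we compute the equivariant Frobenius traces: up to explicit nonzero constants, they are the residual automorphic forms of Langlands. The geometric Langlands equivalence is not used.

\tableofcontents

\section{Introduction}

\subsection{The geometric Langlands program}
Fix an algebraically closed field $k$ of characteristic $p>0$, a prime $\ell\neq p$, and a connected smooth projective curve $X$ of genus $g$ over $k$. Let $G$ be a semisimple group over $k$, and $\Gd$ its dual group over $\Qlb$. For a stack $\cY$, let $\Shv(\cY)$ be the stable $\infty$-category of ind-constructible $\Qlb$-complexes, as in~\cite{AGKRRV}. Let
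\[D^-_c(\cY)\subset\Shv(\cY)\]
consist of the complexes whose perverse cohomology sheaves are constructible and vanish in all sufficiently large degrees.

Let $\Hk$ be the bounded equivariant derived category of the affine Grassmannian $\Gr$. For each $y\in X$ it acts on $\Shv(\Bun_G)$, and we write the action as $K*_y\cF$. Geometric Satake attaches to a representation $V$ of $\Gd$ a perverse sheaf $S_V\in\Hk$. Letting $y$ move gives the Hecke functor
\[H_V:\Shv(\Bun_G)\to\Shv(\Bun_G\times X),\]
normalized so that its restriction to $\Bun_G\times\{y\}$ is $S_V*_y(-)$.

A \emph{unipotent Arthur parameter} is a homomorphism $\sigma:\SL_2\to\Gd$. Let $(e,h,f)$ be the corresponding triple in $\gd$. If $V=\bigoplus V_i$ is the eigenspace decomposition of $h$, put $\VGm=\bigoplus V_i[-i]$. We say that $\cF$ is an \emph{eigensheaf for $\sigma$} if there are isomorphisms, functorial in $V$,
\begin{equation}\label{Eq:Hecke}
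H_V(\cF)\simeq\VGm\ot\cF\boxtimes\Qlb .
\end{equation}
In particular
\begin{equation}\label{Eq:Heckept}
S_V*_y\cF\simeq\VGm\ot\cF\quad\text{for all }y\in X.
\end{equation}

\subsection{Arthur's conjecture}
The parameter $\sigma$ is \emph{distinguished} if it does not factor through a proper Levi subgroup. Its centralizer $A\subset\Gd$ is then finite, and the eigenvalues of $\on{ad}h$ are even~\cite[Chapter 8]{CM}. Arthur~\cite{Arthur} predicted that such a parameter gives a square-integrable spherical automorphic form. These forms are residues of Eisenstein series, in the manner of Langlands~\cite{Langlands}. Uniform treatments are given in~\cite{DHO,KO,Hegde}.

The corresponding problem for sheaves was posed by Lafforgue and Lysenko \cite[\S1.1]{LL}. Ye states it as a conjecture \cite[Conjecture 1.2.1]{Ye}, whose existence part is the following.

\begin{Conj}\label{Conj:Arthur}
For every distinguished $\sigma$, some nonzero complex on $\Bun_G$ satisfies~\eqref{Eq:Heckept}.
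\end{Conj}

The constant sheaf settles the principal case. For $\on{SO}_{2n}$ and the subregular parameter, \cite{LL} constructs a perverse sheaf satisfying~\eqref{Eq:Heckept} modulo almost constant local systems, and leaves open the construction of an exact eigensheaf. For the subregular parameter of $\mathrm G_2$, \cite{Ye} proposes an $S_3$-equivariant candidate.

On the spectral side, Arthur's $\SL_2$ appears through singular support~\cite{AG}; the case of $\mathbb P^1$ is computed in~\cite{VL}. Ben-Zvi, Sakellaridis and Venkatesh construct spectral eigenobjects by an Arthur induction functor \cite[\S\S11.9, 18.5]{BZSV}. Such objects can be carried to $\Bun_G$ wherever the geometric Langlands equivalence is available; see~\cite{GRas} for positive characteristic. As far as we know, neither constructibility nor Frobenius traces have been obtained in this way.

The natural approach would be to take residues of the geometric Eisenstein series of~\cite{BG}. Both \cite[\S1.2]{LL} and \cite[\S1.3]{Ye} point out that no such operation is known. Gaitsgory, Lafforgue and Raskin still list the algebro-geometric meaning of residues as an open problem \cite[\S0.4.9]{GLR}. We construct this operation for all distinguished $\sigma$.

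\subsection{Geometric residues and our construction}\label{Sec:construction}
From now on $\sigma$ is distinguished. Fix $x\in X$ and write $*$ for $*_x$. Fix also a square root of the Tate twist. The construction has two ingredients.

The first is local. Let $\Sigma=e+\gd^f$ be the Slodowy slice, and let $\cO(\Sigma)^\vee$ be the graded dual of its ring of functions. Push $\cO_{\Gd}\boxtimes\cO(\Sigma)^\vee$ forward along the action map $\Gd\times\Sigma\to\gd$. Derived Satake turns the result into an ind-object $\cK$ of $\Hk$, carrying an action of $A$. The details are in~\S\ref{Sec:kernel}. Our residue functor is $\cF\mapsto\cK*\cF$.

The second is global. Choose $T\subset B\subset G$. Let $\Lambda$ be the weight lattice of $\Td$, let $W$ be the Weyl group, and let $2\rho$ be the sum of the positive roots of $G$. The letter $\alpha$ will run over the positive roots of $\Gd$, and $\check{\mathfrak n}$ is the sum of their root spaces. Index the components of $\Bun_B$ by $d\in\Lambda$, with the sign for which $\dim\Bun_B^d-\langle2\rho,d\rangle$ is constant. Using $\mathfrak p^d:\Bun_B^d\to\Bun_G$, put
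\[\Eis^d=\mathfrak p^d_!\Qlb[\langle2\rho,d\rangle](\langle\rho,d\rangle).\]
This lies in $D^-_c(\Bun_G)$ because $\Bun_B^d$ is of finite type. Let $\Psi^d$ be the part of $\Td$-weight $g\sum\alpha-d$ in
\[\bigoplus_i\wedge^i\big(\HH^1(X,\Qlb)(1)\ot\check{\mathfrak n}\big)[i].\]
Only finitely many $\Psi^d$ are nonzero. Define
\[\cE=\Big(\bigoplus_d\Psi^d\ot\Eis^d\Big)^{ss},\qquad\cF_\sigma=\cK*\cE .\]
Here $(-)^{ss}$ is the direct sum of the semisimplified perverse cohomology sheaves, each placed in its own degree.

\begin{Thm}\label{Thm:main}
The complex $\cF_\sigma$ is nonzero, belongs to $D^-_c(\Bun_G)$, and is an eigensheaf for $\sigma$. The isomorphisms~\eqref{Eq:Hecke} can be chosen $A$-equivariant, with $A$ acting diagonally on the right. Every irreducible representation of $A$ occurs in $\cF_\sigma$.

In particular, Conjecture~\ref{Conj:Arthur} holds for all $G$, $X$ and $p$.
\end{Thm}

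\begin{Rq}
We do not claim that $\cF_\sigma$ is bounded below. We do not claim that the isomorphisms~\eqref{Eq:Hecke} are compatible with fusion on powers of $X$. Nor do we compare $\cF_\sigma$ with the Fourier-transform formula proposed in~\cite{Ye}.
\end{Rq}

\begin{Rq}
The conjecture in~\cite{Ye} also asks that all solutions of~\eqref{Eq:Heckept} be sums of shifts of a single one. Read literally, this fails for principal $\sigma$. Take $G\neq1$ simply connected. Pull back a nonzero class of $\HH^4(BG)$ to $\Bun_G$ by evaluation at a point of $X$. The result does not depend on the point, which may therefore be taken different from $y$. By the projection formula, the cone of $\Qlb[-4]\to\Qlb$ satisfies~\eqref{Eq:Heckept}, and it does not split. We leave open uniqueness under the stronger condition~\eqref{Eq:Hecke}.
\end{Rq}

\section{Main results}

We show that $\cF_\sigma\neq0$ by computing its Frobenius traces. The same computation justifies the word ``residue''.

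Suppose that $X$ and $x$ are defined over $\FF_q$, and let
\[\zeta(t)=\frac{P(t)}{(1-t)(1-qt)}\]
be the zeta function of $X$. Identify $\Qlb$ with $\CC$. As the square root $\sqrt q$ we take the trace of Frobenius on the complex $\Qlb[-1](-\frac12)$. It is used to define $q^{\langle\rho,d\rangle}$ and $q^{h/2}\in\Gd$. For $b\in\Bun_G(\FF_q)$ and $z\in\Td$, the Eisenstein series is
\[E(b,z)=\sum_d\Tr(\Fr;\Eis^d_b)\,z^d .\]
Put
\begin{equation}\label{Eq:PsiDelta}
\Psi=\prod_{\alpha}z^{-g\alpha}P(q^{-1}z^\alpha),\qquad
\Delta=\prod_{\alpha}\frac{1-z^\alpha}{1-qz^\alpha},\qquad
E^*=\frac{\Psi}{\Delta}E .
\end{equation}
The factor $\Psi/\Delta$ removes the poles of $E$, and $E^*(b,z)$ is a $W$-invariant Laurent polynomial (\S\ref{Sec:Eis}). We regard it as a class function on $\Gd$. Let $m_1,\dots,m_r$ be the degrees of the basic invariants of $W$. For $a\in A$, put
\begin{equation}\label{Eq:c}
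c(a)=\frac{\prod_j(1-q^{m_j})}{\det(1-q^{-1}aq^{h/2};\gd^f)} .
\end{equation}

\begin{Thm}\label{Thm:trace}
For $b\in\Bun_G(\FF_q)$, the cohomology of the stalk $(\cF_\sigma)_b$ is finite-dimensional in each weight. For $a\in A$, the sum over all weights of the alternating traces of $a\Fr$ converges absolutely, and
\[\Tr\big(a\Fr;(\cF_\sigma)_b\big)=c(a)\,E^*(b,aq^{h/2}).\]
As a function of $b$, this is nonzero and square-integrable.
\end{Thm}

The properties of the function $E^*(\,\cdot\,,aq^{h/2})$ belong to the known theory of the residual spectrum~\cite{KO}. The new assertion is the equality.

\begin{Rq}
For the subregular parameter of $\mathrm G_2$ we have $A=S_3$. The space $\gd^f$ is the permutation representation in weight $-2$ plus the sign representation in weight $-4$. Thus $\cF_\sigma$ has three nonzero isotypic components, as the candidate of~\cite{Ye} does, and
\[\frac{(1-q^2)(1-q^6)}{c(a)}=\begin{cases}
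(1-q^{-3})(1-q^{-6}),&a\text{ of order }3;\\
(1+q^{-3})(1-q^{-2})(1-q^{-4}),&a\text{ of order }2;\\
(1-q^{-3})(1-q^{-2})^3,&a=1.\end{cases}\]
The parameters $\mathrm F_4(a_3)$ and $\mathrm E_8(a_7)$ give eigensheaves with $S_4$- and $S_5$-symmetry.
\end{Rq}

\subsection{Two results on the affine Grassmannian}
For dominant $\lambda\in\Lambda$, let $j_\lambda:\Gr^\lambda\to\Gr$ be the corresponding orbit, of dimension $n_\lambda$. Let $i_\lambda$ be the inclusion of its base point in $\Gr$. Let $|\lambda|$ be the sum of the coordinates of $\lambda$ in the basis of fundamental weights. The normalized costalk of a complex $K$ is
\[K_\lambda=i_\lambda^!K[n_\lambda](n_\lambda/2).\]

\begin{Thm}[\S\S\ref{Sec:decay} and \ref{Sec:constr}]\label{Thm:decay}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item[i)] For all $\lambda$ and $n$, the space $\HH^n(\cK_\lambda)$ is finite-dimensional and has weights $\leq n+\dim G$. It vanishes for $n>C-|\lambda|$.
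\item[ii)] If $\cF\in D^-_c(\Bun_G)$ lies in perverse degrees $\leq0$, then $\cK*\cF$ belongs to $D^-_c(\Bun_G)$ and lies in perverse degrees $\leq C+\dim G/B$.
\end{enumerate}
\end{Thm}

Part i) comes from the weights of a line bundle on the Springer fibre of $e$. Kazhdan and Okounkov~\cite{KO}, followed by Hegde~\cite{Hegde}, use this geometry for square-integrability. We apply it to cohomological degrees instead of absolute values. In the principal case, the phenomenon is akin to the infinite connectivity of the dualizing complex of $\Gr$; compare~\cite{Beraldo}.

Convolution at $x$ clearly commutes with $H_V$ over $X-x$. Extending this across $x$ meets an obstruction, which vanishes for $\cK$ by parity.

\begin{Thm}[\S\ref{Sec:commute}]\label{Thm:commute}
For $\cF\in\Shv(\Bun_G)$ there is an $A$-equivariant isomorphism on $\Bun_G\times X$
\[H_V(\cK*\cF)\simeq\cK*H_V(\cF).\]
\end{Thm}

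\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Theorem~\ref{Thm:decay} gives $\cF_\sigma\in D^-_c(\Bun_G)$. Let $V$ be irreducible. Theorem~\ref{Thm:commute}, Proposition~\ref{Pp:constant} and Proposition~\ref{Pp:kernel} give in turn
\[H_V(\cK*\cE)\simeq\cK*H_V(\cE)\simeq(\cK*S_V*\cE)\boxtimes\Qlb\simeq\VGm\ot\cF_\sigma\boxtimes\Qlb .\]
These isomorphisms are $A$-equivariant. They extend functorially to all $V$ through the isotypic decomposition.

Proposition~\ref{Pp:nonzero} shows that $\cF_\sigma\neq0$. By~\eqref{Eq:Hecke}, the set of irreducible representations of $A$ occurring in $\cF_\sigma$ is stable under taking constituents of tensor products with $V|_A$. Every irreducible representation of $A$ occurs in some $V|_A$, so this set contains all of them.
\end{proof}

\section{The kernel attached to a Slodowy slice}

\subsection{Derived Satake with weights}
Identify $\gd$ with $\gd^*$ by an invariant form. Grade $\cO=\cO(\gd)$ by putting linear forms in degree $2$. Let $\Mod$ be the abelian category of graded $\Gd$-equivariant $\cO$-modules, with shift $M\langle n\rangle_i=M_{i+n}$. Call a module \emph{free} if it is a sum of modules $V\ot\cO\langle n\rangle$. Since $\Gd$ is reductive, free modules are projective and $\Mod$ has global dimension at most $\dim G$. Finitely generated projective modules are free.

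Let $\cB$ be the variety of Borel subalgebras of $\gd$. Let $\tilde\cN\subset\tilde{\mathfrak g}\subset\cB\times\gd$ be the Springer and Grothendieck--Springer varieties. Let $L_\lambda$ be the line bundle on $\cB$ whose fibre at $\frb$ is dual to the $\frb$-stable line in the irreducible representation $V_\lambda$. Put
\[N_\lambda=\Gamma(\tilde\cN,L_\lambda)\in\Mod .\]
For dominant $\lambda$, the higher cohomology of $L_\lambda$ on $\tilde\cN$ and on $\tilde{\mathfrak g}$ vanishes~\cite{Broer}.

Let $\Hk_m$ be the mixed version of $\Hk$ over $\FF_p$, with $S_V$ pure of weight $0$. In this section $p^{1/2}$ is the Frobenius eigenvalue on $\Qlb(-\frac12)$, and $\Hom$ between sheaves always means geometric morphisms. We use two known results. They pass from $\CC$ to characteristic $p$ by the comparison of \cite[\S6]{BBD}.

\smallskip\noindent
\textbf{(S1)} (Bezrukavnikov--Finkelberg \cite[Theorems 4 and 5]{BF}.) The rule $V\ot\cO\langle n\rangle\mapsto S_V[n]$ extends to a fully faithful monoidal functor from finitely generated free modules to the homotopy category of $\Hk$.

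\smallskip\noindent
\textbf{(S2)} (Ginzburg--Riche \cite[\S1.7]{GR}.) There are isomorphisms of free graded $\HH^\bullet_T(\mathrm{pt})$-modules
\[\HH_T^\bullet\big((S_V)_\lambda\big)\simeq\big(V\ot\Gamma(\tilde{\mathfrak g},L_\lambda)\big)^{\Gd},\]
under which convolution corresponds to multiplication of sections.

\smallskip
In both statements Frobenius acts in degree $n$ by the scalar $p^{n/2}$. Indeed it acts in this way on $\HH_T^\bullet(\Gr,S_V)$, by the decomposition into weight functors. This cohomology is faithful on the objects in (S1), and it contains the equivariant costalks in (S2).

Dividing (S2) by $\HH_T^{>0}(\mathrm{pt})$ gives
\begin{equation}\label{Eq:costalk}
\HH^\bullet\big((S_V)_\lambda\big)\simeq(V\ot N_\lambda)^{\Gd}.
\end{equation}
This is natural for all the morphisms in (S1). To see it, note that a morphism $S_V\to S_{V'}[n]$ acts by convolution with a class in $\Hom(S_{\mathbf 1},S_{V'\ot V^*}[n])$, followed by contraction of $V^*\ot V$. For $\lambda=0$, (S2) sends these classes to functions on $\tilde{\mathfrak g}$ by an injective, graded, equivariant homomorphism $\cO\to\cO(\tilde{\mathfrak g})$. In degree $2$ the target is the sum of $\gd^*$ and a trivial representation. So this homomorphism is the usual pullback, once the invariant form is suitably scaled on each simple factor.

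\begin{Lm}\label{Lm:S}
There is a continuous exact monoidal functor
\[\bS:D(\Mod)\to\Ind\Hk_m,\qquad V\ot\cO\langle n\rangle\mapsto S_V[n](n/2).\]
For $M,M'\in\Mod$ with $M$ finitely generated, it satisfies
\begin{align}
\Hom(\bS M,\bS M'[n])&=\bigoplus_{i+j=n}\Ext^j(M,M'\langle i\rangle),\label{Eq:SHom}\\
\HH^n\big((\bS M')_\lambda\big)&=\bigoplus_{i-j=n}\Tor^{\cO}_j(M',N_\lambda)^{\Gd}_i .\label{Eq:STor}
\end{align}
Frobenius acts on the summand $(i,j)$ by $p^{i/2}$.
\end{Lm}

\begin{proof}
Let $K,K'$ be finite sums of objects $S_V[n](n/2)$. Frobenius acts on $\Hom(K,K'[i])$ by $p^{i/2}$, so for $i\neq0$ there are neither invariants nor coinvariants. Hence the space of maps $K\to K'$ in $\Hk_m$ is discrete and equals $\Hom(K,K')$. Thus (S1) lifts to a monoidal functor into the $\infty$-category $\Hk_m$. It extends to bounded complexes of finitely generated free modules, since these form the stable envelope of the additive category. It then extends to their ind-completion, which is $D(\Mod)$; see \cite[\S\S1.3.3, 4.8.1]{Lurie}.

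For projective modules the two formulas follow from (S1) and~\eqref{Eq:costalk}. In general, finite projective resolutions give spectral sequences whose second pages are the right-hand sides. The later differentials change the Frobenius eigenvalue, so they vanish. The eigenvalues also split the resulting filtrations.
\end{proof}

\subsection{Definition of the kernel}\label{Sec:kernel}
For $M\in\Mod$, put $\kappa(M)=M\ot_\cO\cO(\Sigma)$. Grade it by the sum of the given degree and the $h$-weight. This makes sense because the ideal of $\Sigma$ is homogeneous for that sum. The ring $\cO(\Sigma)$ is polynomial on generators of positive even degrees.

The functor $\kappa$ is pullback along the smooth affine morphism
\[\Sigma/\Gm\to\gd/(\Gd\times\Gm).\]
So it is exact, and its right adjoint $\kappa_*$ is exact and satisfies the projection formula. Moreover $(\kappa_*N)^{\Gd}=N$ as graded vector spaces. Define
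\[\cI=\kappa_*\big(\cO(\Sigma)^\vee\big),\qquad\cK=\bS(\cI).\]
The morphism above factors through $\Sigma/(A\times\Gm)$, so $A$ acts on $\cI$ and on $\cK$. By adjunction,
\begin{equation}\label{Eq:inj}
\Hom(M,\cI\langle i\rangle)=\big(\kappa(M)_{-i}\big)^*.
\end{equation}
In particular $\cI$ is injective in $\Mod$. When weights matter, $\VGm$ stands for $\bigoplus V_i[-i](-i/2)$.

\begin{Pp}\label{Pp:kernel}
There are $A$-equivariant isomorphisms
\[S_V*\cK\simeq\VGm\ot\cK\simeq\cK*S_V\]
in $\Ind\Hk_m$. Moreover $\Hom(\cK,\cK[n])=0$ for odd $n$.
\end{Pp}

\begin{proof}
We have $\kappa(V\ot\cO)=V\ot\cO(\Sigma)$, with $V$ graded by $h$ and acted on by $A$. The projection formula gives the first assertion.

Since $\on{ad}h$ has even eigenvalues, $\sigma(-1)$ is central. Hence $\sigma(-1)\cdot(-1)^{\deg}$ is an involution of every $M\in\Mod$, and $\kappa$ turns it into the parity operator. Let $M$ be its $(-1)$-eigenspace in $\cI$. Then $\kappa(M)_0=0$, so $\Hom(M,\cI)=0$ by~\eqref{Eq:inj}, and $M=0$. Thus $\kappa(\cI)$ lives in even degrees.

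Write $\cI$ as the union of an increasing sequence of finitely generated submodules $M_s$. By~\eqref{Eq:SHom} and~\eqref{Eq:inj},
\[\Hom(\bS M_s,\cK[n])=\big(\kappa(M_s)_{-n}\big)^*.\]
These groups vanish for odd $n$, and the transition maps are surjective for all $n$. The Milnor exact sequence finishes the proof.
\end{proof}

\subsection{Decay of the costalks}\label{Sec:decay}
The group $\Gm$ acts on $\cB$ through $h$. It preserves the Springer fibre $\cB_e=\{\frb\mid e\in\frb\}$.

\begin{Lm}\label{Lm:weight}
At a $\Gm$-fixed point of $\cB_e$, the fibre of $L_\lambda$ has weight at most $-|\lambda|$.
\end{Lm}

\begin{proof}
By additivity it suffices to treat a fundamental weight of $\gd$. The $\frb$-stable line of $V_\lambda$ is killed by $e$ and preserved by $h$. So $h$ acts on it by an integer $m\geq0$. If $m=0$, the line is stable under $\mathfrak{sl}_2$. Then $\sigma$ factors through a proper parabolic subgroup, hence through one of its Levi subgroups. This is excluded, so $m\geq1$.
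\end{proof}

\begin{Lm}\label{Lm:BB}
Let $\cV$ be a bounded complex of $\Gm$-equivariant vector bundles on $\cB$, acyclic outside $\cB_e$. There is a constant $C$ such that, for all dominant $\lambda$, the $\Gm$-weights of $\HH^\bullet(\cB,\cV\ot L_\lambda)$ are at most $C-|\lambda|$.
\end{Lm}

\begin{proof}
Let $Z_0$ be a component of $\cB^{\Gm}$. Let $T^+$ and $T^-$ be the parts of $T\cB|_{Z_0}$ of positive and negative weights. Let $Z$ be the Bia{\l}ynicki-Birula stratum over $Z_0$ tangent to $T^+$. These strata filter $\cB$, so it suffices to bound the cohomology with supports in each $Z$.

Suppose $Z_0$ does not meet $\cB_e$. Since $\cB_e$ is closed and $\Gm$-stable, $Z$ does not meet it either, and $Z$ contributes nothing.

Otherwise, filter by the order of the pole along $Z$ and by the order of vanishing along $Z_0$. These filtrations are finite in each weight. Up to shift, the graded pieces are
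\[\RG\big(Z_0,\ \cV\ot L_\lambda\ot\Sym^i(T^+)^*\ot\Sym^jT^-\ot\det T^-\big).\]
The last three factors have weights $\leq0$. By Lemma~\ref{Lm:weight}, we may take for $C$ the largest weight of a term of $\cV$ at a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:decay} i)]
By~\eqref{Eq:STor} and the projection formula,
\begin{equation}\label{Eq:Kcostalk}
\HH^n(\cK_\lambda)=\bigoplus_{0\leq j\leq\dim G}\Tor_j^{\cO(\Sigma)}\big(\cO(\Sigma)^\vee,\kappa N_\lambda\big)_{n+j}.
\end{equation}
The $j$-th summand has Frobenius weight $n+j$, which gives the bound on weights.

The module $\cO(\Sigma)^\vee$ has an exhaustive increasing filtration by copies of the residue field at $e$. These copies lie in degrees $\leq0$, with finitely many in each degree. It therefore suffices to show that the derived fibre of $N_\lambda$ at $e$ is finite-dimensional, with $\Gm$-weights at most $C-|\lambda|$.

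By base change for $\tilde\cN\to\gd$, this fibre is $\RG(\cB,\Kos\ot L_\lambda)$. Here $\Kos$ is the Koszul complex of the section $e$ of the bundle with fibres $\gd/[\frb,\frb]$. It is $\Gm$-equivariant, independent of $\lambda$, and acyclic outside $\cB_e$. So Lemma~\ref{Lm:BB} applies.
\end{proof}

\subsection{Weights of costandard sheaves}
Put $\nabla_\lambda=j_{\lambda*}\Qlb[n_\lambda](n_\lambda/2)$. We need a bound on its weights which is uniform in $\lambda$. It follows from Hilbert's syzygy theorem.

\begin{Lm}\label{Lm:nabla}
The complex $\nabla_\lambda$ has weights $\leq\dim G$.
\end{Lm}

\begin{proof}
For $K\in\Hk_m$, define $\bM(K)\in\Mod$ by
\[\Hom(M,\bM(K))=\Hom(\bS M,K)\]
for finitely generated free $M$. This functor is cohomological. Since the $S_V$ generate $\Hk$, the module $\bM(K)$ is finitely generated, and it vanishes only for $K=0$.

Call $K$ \emph{good} if Frobenius acts trivially on all these spaces $\Hom(\bS M,K)$. By Verdier duality, $\Hom^\bullet(S_V,\nabla_\lambda)$ embeds in an equivariant costalk as in (S2). So $\nabla_\lambda$ is good.

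If $K$ is good, choose a surjection $M\to\bM(K)$ with $M$ finitely generated and free. The corresponding map $\bS M\to K$ is Frobenius invariant, so it comes from $\Hk_m$. Its fibre $K'$ is good, and $\bM(K')$ is the kernel of the surjection. After $\dim G$ such steps the module is free. We can then choose the surjection to be an isomorphism, and the next fibre is zero.

Thus $\nabla_\lambda$ is an iterated extension of complexes $\bS(M_j)[j]$, with $M_j$ free and $0\leq j\leq\dim G$. The $j$-th one is pure of weight $j$.
\end{proof}

\section{Convolution with the kernel}

\subsection{Constructibility}\label{Sec:constr}
\begin{proof}[Proof of Theorem~\ref{Thm:decay} ii)]
Enumerate the orbits of $\Gr$ compatibly with the closure order. Taking sections with supports writes $\cK$ as a sequential colimit with successive cones $j_{\lambda*}j_\lambda^!\cK$.

Let $\cH^\lambda$ be the stack of modifications at $x$ of type exactly $\lambda$. Its two projections $\pi_\lambda,\pi'_\lambda$ to $\Bun_G$ are smooth of relative dimension $n_\lambda$. The stabilizer of a point of $\Gr^\lambda$ is connected, so $j_\lambda^!\cK$ has constant cohomology sheaves. Hence
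\begin{equation}\label{Eq:piece}
(j_{\lambda*}j_\lambda^!\cK)*\cF=\pi_{\lambda*}\big(\cK^\lambda\ot(\pi'_\lambda)^*\cF[n_\lambda](n_\lambda/2)\big),
\end{equation}
where the $i$-th cohomology sheaf of $\cK^\lambda$ is constant with fibre $\HH^i(\cK_\lambda)$.

The orbit $\Gr^\lambda$ is equivariantly an affine bundle over a partial flag variety. So $\pi_\lambda$ is an affine morphism followed by a proper one with fibres of dimension at most $\dim G/B$. By Artin's theorem \cite[4.1.1, 4.2.4]{BBD}, $\pi_{\lambda*}$ raises perverse degrees by at most $\dim G/B$. This bound is independent of $\lambda$.

By part i), the complex~\eqref{Eq:piece} therefore has constructible cohomology and lies in perverse degrees at most
\[C+\dim G/B-|\lambda| .\]
As $G$ is semisimple, only finitely many $\lambda$ contribute in any given degree.
\end{proof}

\begin{Rq}\label{Rq:pieces}
Truncating $\cK^\lambda$ in~\eqref{Eq:piece} gives the following description. Up to complexes in arbitrarily negative degrees, $\cK*\cF$ is a finite iterated extension of the complexes
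\[\HH^i(\cK_\lambda)\ot(\nabla_\lambda*\cF)[-i].\]
This description is $A$-equivariant and is valid over any field of definition.
\end{Rq}

\subsection{Commutation with Hecke functors}\label{Sec:commute}
\begin{proof}[Proof of Theorem~\ref{Thm:commute}]
We may assume $V$ irreducible. We use the family underlying Gaitsgory's construction of central sheaves~\cite{Gaitsgory}. Consider the stack over $X$ classifying a point $y$, two $G$-bundles on the formal neighbourhood of $x\cup y$, and an isomorphism between them away from $x\cup y$. Let $\Hk_X$ be its bounded constructible derived category. Let $i$ and $j$ be the inclusions of the loci $y=x$ and $y\neq x$.

Convolving $S_V$ at $y$ with $K$ at $x$, in the two possible orders, gives exact functors $u,u':\Hk\to\Hk_X$. As kernels, $u(K)$ and $u'(K)$ define the functors
\[\cF\mapsto H_V(K*\cF)\quad\text{and}\quad\cF\mapsto K*H_V(\cF).\]
Functorially in $K$, we have
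\[j^*u(K)\simeq j^*u'(K),\qquad i^*u(K)=S_V*K,\qquad i^*u'(K)=K*S_V .\]
Both $u(K)$ and $u'(K)$ are proper direct images of twisted products which are locally constant along $X$. So the purity map $i^*[-2](-1)\to i^!$ is an isomorphism on them. All these functors, maps and adjunctions extend to ind-objects.

The localization triangle gives an exact sequence
\[\Hom(u\cK,u'\cK)\to\Hom(j^*u\cK,j^*u'\cK)\to\Hom(S_V*\cK,\cK*S_V[-1]).\]
The weights of $h$ on $V$ all have the same parity, because $\sigma(-1)$ is central. By Proposition~\ref{Pp:kernel}, the last group is zero. Hence the isomorphism over $X-x$ extends to a map $\varphi:u\cK\to u'\cK$. After averaging, $\varphi$ is $A$-equivariant.

The cone of $\varphi$ has the form $i_*K_0$, and the purity map is an isomorphism on it. But on an object $i_*K_0$, the purity map is multiplication by the restriction to $x$ of the cycle class of $x$. That restriction is zero. Therefore $K_0=0$ and $\varphi$ is an isomorphism.
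\end{proof}

\subsection{Eisenstein sheaves}
\begin{Pp}\label{Pp:constant}
We have $H_V(\cE)\simeq(S_V*\cE)\boxtimes\Qlb$.
\end{Pp}

\begin{proof}
Call a complex on $\Bun_G\times X$ \emph{constant along $X$} if it is a locally finite sum of complexes $Q'[n]\boxtimes\Qlb$, with $Q'$ irreducible and perverse. Direct summands inherit this property.\footnote{Splittings found on the open substacks of finite type can be chosen compatibly. Indeed, those inducing the identity on perverse cohomology form finite-dimensional affine spaces, so the Mittag-Leffler condition holds.} It suffices to prove that $H_V(Q)$ is constant along $X$ for every irreducible constituent $Q$ of $\Eis^d$. Restriction to $x$ then identifies the first factor.

Assume first that the derived group is simply connected, allowing $G$ to be reductive. Let $\overline\Eis{}^d$ be the direct image of the intersection complex of Drinfeld's compactification $\overline\Bun{}_B^d$. It is semisimple by the decomposition theorem. By \cite[Theorem 2.1.5]{BG}, $H_V(\overline\Eis{}^d)$ is a finite sum of shifts of complexes $\overline\Eis{}^{d'}\boxtimes\Qlb$. So the claim holds for the constituents of $\overline\Eis{}^d$.

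The boundary strata of $\overline\Bun{}_B^d$ are products of $\Bun_B^{d-\mu}$ with configuration spaces of points on $X$, where $\mu$ is a nonzero sum of positive roots of $\Gd$. On each stratum, the intersection complex is pulled back from the configuration space \cite[Theorem 1.12]{BFGM}. Over an open substack of $\Bun_G$ of finite type, only finitely many $\mu$ occur. By induction, $\Eis^d$ lies there in the triangulated category generated by the $\overline\Eis{}^{d'}$. Hence $Q$ is a constituent of one of them.

In general, choose a central extension $G'\to G$ by a torus, with $[G',G']$ simply connected. Each component of $\Bun_G$ is the image of a component of $\Bun_{G'}$ under a smooth map with connected fibres. Pullback along it is fully faithful on perverse sheaves, up to shift, and preserves irreducibility. It is compatible with Eisenstein sheaves and with Hecke functors. The complex $H_V(Q)$ is semisimple by the decomposition theorem. Its irreducible summands become constant along $X$ after pullback, so they are constant along $X$.
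\end{proof}

\section{Equivariant Frobenius traces}

\subsection{Classes of unbounded complexes}
To cover curves that are not defined over a finite field, we work with classes of Galois modules. Let $k_0\subset k$ be a finitely generated field over which $X$ and $x$ are defined. Over $k_0$, mixedness and weights are defined by spreading out over a variety with function field $k_0$.

Let $R$ be the Grothendieck ring of mixed Galois modules of $k_0$, tensored with $\Qlb$. By Chebotarev's theorem, an identity in $R$ may be checked on Frobenius traces at the finite-field points of a dense open subset of that variety. The ring $R$ is graded by weight. Let $\hat R$ be the ring of series $\sum_{w\leq w_0}r_w$ with $r_w$ of weight $w$. Put
\[\bv=\big[\Qlb[-1](-\tfrac12)\big],\qquad\bq=\bv^2 .\]

Call a complex $K$ of Galois modules \emph{summable} if its cohomology groups are finite-dimensional and mixed, vanish in large degrees, and there is a constant $w$ such that $\HH^n(K)$ has weights $\leq n+w$ for all $n$. It then has a class $[K]=\sum(-1)^n[\HH^nK]\in\hat R$. If $A$ acts on $K$, put
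\[[K]_a=\sum_\tau\on{tr}(a;\tau)\,[\Hom_A(\tau,K)],\]
where $\tau$ runs over the irreducible representations of $A$.

In~\eqref{Eq:PsiDelta} and~\eqref{Eq:c}, replace $\sqrt q$ by $\bv$, and replace $P(t)$ by $\sum_i(-t)^i[\wedge^i\HH^1(X)]$. This defines $\Psi\in R[\Lambda]$, a power series $\Delta$ in the $z^\alpha$, and a unit $c(a)\in\hat R$. By construction, $\Psi=\sum_d[\Psi^d]z^{-d}$.

Write $\coef{\phi}$ for the coefficient of $z^0$ in a series $\phi$, and $\chi_V$ for the character of $V$.

\begin{Lm}\label{Lm:zero}
We have $[(S_V)_0]=\coef{\chi_V\Delta}$ and $[\cK_0]_a=c(a)$.
\end{Lm}

\begin{proof}
The module $N_0$ is the ring of functions on the nilpotent cone. In view of~\eqref{Eq:costalk}, the first equality is Hesselink's formula for its graded multiplicities~\cite{Hesselink}.

The nilpotent cone is cut out by a regular sequence of invariants of degrees $2m_j$. By~\eqref{Eq:Kcostalk} and the Koszul resolution, $[\cK_0]_a$ is the product of $\prod(1-\bq^{m_j})$ with the graded trace of $a$ on $\cO(\Sigma)^\vee=\Sym\gd^f$. A vector of $\gd^f$ of $h$-weight $m$ has degree $m-2$ there. This gives~\eqref{Eq:c}.
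\end{proof}

\subsection{Normalized Eisenstein series}\label{Sec:Eis}
We recall some facts over a finite field; see \cite{Harder} and \cite[II.1.7, IV.1]{MW}. The series $E(b,z)$ converges when all $|z^\alpha|<q^{-1}$, and is rational in $z$. We let $\Hk$ act so that on functions it acts by right translations. Then $S_V$ acts on $E(\,\cdot\,,z)$ by $\chi_V(z)$.

The constant term of $E$ at a $T$-bundle of degree $d$ is its average over the $B$-bundles inducing that $T$-bundle. It equals
\[q^{-\langle\rho,d\rangle}\sum_{w\in W}(wz)^d\prod_{\alpha:\,w\alpha<0}q^{1-g}\frac{\zeta(z^\alpha)}{\zeta(q^{-1}z^\alpha)} .\]
We have $\Psi/\Delta=\prod_\alpha\nu(z^\alpha)$, where
\[\nu(t)=t^{-g}P(t/q)\,\frac{1-qt}{1-t}.\]
The functional equation $P(1/qt)=q^{-g}t^{-2g}P(t)$ gives
\[\nu(t^{-1})/\nu(t)=q^{1-g}\zeta(t)/\zeta(t/q).\]
So the constant term of $E^*$ is
\begin{equation}\label{Eq:CT}
q^{-\langle\rho,d\rangle}\,\Xi(z^d\Psi),\qquad\text{where }\Xi(\phi)=\sum_{w\in W}w(\phi/\Delta).
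\end{equation}
The operator $\Xi$ is Hall--Littlewood symmetrization. It takes Laurent polynomials to invariant Laurent polynomials and is linear over the latter. A Borel Eisenstein series is determined by its constant term and has no further poles. Hence $E^*(b,z)$ is a $W$-invariant Laurent polynomial. Related factorizations into a symmetrization and a zeta factor appear in~\cite{KO,Raskin}.

Return to $k_0$. Let $Y$ be a separated algebraic space of finite type over $k_0$, with a map $\pi:Y\to\Bun_G$. Put
\[\Gamma_Y(\cF)=\RG_c(Y_{\bar k_0},\pi^*\cF),\quad E_Y=\sum_d[\Gamma_Y(\Eis^d)]z^d,\quad E^*_Y=\Psi\Delta^{-1}E_Y .\]
The series $E_Y$ is supported in finitely many translates of $\sum\NN\alpha$. So $E_Y^*$ is well defined and has the same property. Taking Frobenius traces of its coefficients shows that it is $W$-invariant. A $W$-invariant subset of finitely many such translates is finite. Therefore
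\[E_Y^*\in R[\Lambda]^W .\]

\subsection{The trace formula}
\begin{Thm}\label{Thm:class}
The complex $\Gamma_Y(\cF_\sigma)$ is summable, and for $a\in A$,
\[[\Gamma_Y(\cF_\sigma)]_a=c(a)\,E_Y^*(a\bv^h).\]
\end{Thm}

\begin{proof}
Write $E_Y^*=\sum_Vr_V\chi_V$, a finite sum with $r_V\in R$. We first show that for every $K\in\Hk_m$,
\begin{equation}\label{Eq:local}
[\Gamma_Y(K*\cE)]=\sum_Vr_V\,[(K*S_V)_0].
\end{equation}
Both sides are additive in $K$ and compatible with tensoring by Frobenius modules. So we may take $K=S_{V'}$. The left side involves only the restriction of $\cE$ to an open substack of finite type, where semisimplification does not change classes. The Hecke property of Eisenstein series shows that it equals
\[\coef{\chi_{V'}\Psi E_Y}=\coef{\chi_{V'}E_Y^*\Delta}=\sum_Vr_V\coef{\chi_{V'\ot V}\Delta}.\]
By Lemma~\ref{Lm:zero}, this is the right side.

We now pass from $K$ to $\cK$. The complex $\cE$ has weights $\leq w$ for some $w$, by \cite{Deligne} and \cite[5.4.1]{BBD}. By Lemma~\ref{Lm:nabla} and the properness of convolution, $\Gamma_Y(\nabla_\lambda*\cE)$ has weights $\leq w+\dim G$. By Theorem~\ref{Thm:decay}, all the complexes
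\[\HH^i(\cK_\lambda)\ot\Gamma_Y(\nabla_\lambda*\cE)[-i]\]
therefore have weights $\leq w+2\dim G$. The functor $\Gamma_Y$ raises degrees by a bounded amount. So, by \S\ref{Sec:constr}, only finitely many of these complexes have cohomology above any given degree. It follows that only finitely many contribute to any given weight. Remark~\ref{Rq:pieces} now shows that $\Gamma_Y(\cF_\sigma)$ is summable, and that in $\hat R$
\[[\Gamma_Y(\cF_\sigma)]_a=\sum_\lambda[\cK_\lambda]_a\,[\Gamma_Y(\nabla_\lambda*\cE)].\]

The same filtration of $\cK$ gives
\[[(\cK*S_V)_0]_a=\sum_\lambda[\cK_\lambda]_a\,[(\nabla_\lambda*S_V)_0].\]
This sum is finite: by adjunction, the term $\lambda$ vanishes unless $\Gr^\lambda$ lies in the support of $S_{V^*}$.

Apply~\eqref{Eq:local} to each $\nabla_\lambda$, and then use Proposition~\ref{Pp:kernel}. We obtain
\[[\Gamma_Y(\cF_\sigma)]_a=\sum_Vr_V\,[(\cK*S_V)_0]_a=\sum_Vr_V\,\chi_V(a\bv^h)\,[\cK_0]_a .\]
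Lemma~\ref{Lm:zero} concludes the proof.
\end{proof}

\subsection{Applications}
\begin{Pp}\label{Pp:nonzero}
For every $a\in A$ there is a $Y$ with $E_Y^*(a\bv^h)\neq0$. In particular $\cF_\sigma\neq0$.
\end{Pp}

\begin{proof}
For $d\in\Lambda$, modify the trivial $T$-bundle at $x$ to get a $T$-bundle of degree $d$ over $k_0$. Let $Y_d$ classify the $B$-bundles inducing it, together with a level structure for the unipotent radical of $B$ along a large multiple of $x$. This is a separated algebraic space of finite type. Over a finite field, summation over its points is a fixed power of $q$ times the constant term. By~\eqref{Eq:CT}, $E^*_{Y_d}$ is a power of $\bv$ times $\Xi(z^d\Psi)$.

Suppose that $\Xi(z^d\Psi)$ vanishes at $a\bv^h$ for every $d$. These values are polynomials in $\bv^{\pm1}$ and the classes $[\wedge^i\HH^1(X)]$. So they can all be specialized at one smooth closed point where $X$ has good reduction, say with residue field $\FF_q$. Let $z_0\in\Td$ be conjugate to $aq^{h/2}$. Then
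\[\Xi(\phi\Psi)(z_0)=0\quad\text{for all }\phi\in\CC[\Lambda].\]

Since $a$ has finite order and $\on{ad}h$ has even eigenvalues, every $|z_0^\alpha|$ is an integral power of $q$. The zeros of $P$ have absolute value $q^{-1/2}$. Thus $\Psi$ has no zero on $Wz_0$.

Let $\mathfrak m$ be the maximal ideal of $z_0$ in $\CC[\Lambda]^W$. We can choose $\phi$ with $\phi\Psi\equiv1$ modulo $\mathfrak m\,\CC[\Lambda]$. By the linearity of $\Xi$ over invariants, $\Xi(1)(z_0)=0$. This contradicts Macdonald's identity~\cite{Macdonald}
\[\Xi(1)=\sum_{w\in W}q^{l(w)} .\]
Finally $c(a)$ is a unit of $\hat R$, so Theorem~\ref{Thm:class} gives $\cF_\sigma\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:trace}]
Apply Theorem~\ref{Thm:class} with $k_0=\FF_q$ and $Y$ the point $b$. The element $E_Y^*(a\bv^h)$ involves finitely many weights. The expansion of $c(a)$ is a polynomial times geometric series whose ratios have absolute value at most $q^{-1}$. This proves the convergence and the formula. The proof of Proposition~\ref{Pp:nonzero} shows that the function has a nonzero constant term.

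For square-integrability we recall the argument of~\cite{KO,Hegde}. Let $\Kos'$ be the Koszul complex of the vector field $e$ on $\cB$. Extend the notation $L_\mu$ multiplicatively to all $\mu\in\Lambda$. By Weyl's character formula, the value of $\Xi(z^{-\mu})$ at $aq^{h/2}$ is the trace of $(a,\sqrt q)\in A\times\Gm$ on $\RG(\cB,\Kos'\ot L_\mu)$. The dimension of this cohomology grows polynomially in $\mu$. Applying Lemma~\ref{Lm:BB} to each monomial of $\Psi$, we see that
\[\Xi(z^{-\lambda}\Psi)(aq^{h/2})\]
decays exponentially in $|\lambda|$ for dominant $\lambda$. In view of~\eqref{Eq:CT}, this is Langlands' criterion for square-integrability \cite[I.4.11]{MW}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AG} D. Arinkin, D. Gaitsgory, Singular support of coherent sheaves and the geometric Langlands conjecture, Selecta Math. 21 (2015), 1--199.
\bibitem{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support, arXiv:2010.01906.
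\bibitem{Arthur} J. Arthur, Unipotent automorphic representations: conjectures, Ast\'erisque 171--172 (1989), 13--71.
\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, Faisceaux pervers, Ast\'erisque 100 (1982).
\bibitem{BZSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, Relative Langlands duality, arXiv:2409.04677.
\bibitem{Beraldo} D. Beraldo, Tempered D-modules and Borel--Moore homology vanishing, Invent. Math. 225 (2021), 453--528.
\bibitem{BF} R. Bezrukavnikov, M. Finkelberg, Equivariant Satake category and Kostant--Whittaker reduction, Mosc. Math. J. 8 (2008), 39--72.
\bibitem{BFGM} A. Braverman, M. Finkelberg, D. Gaitsgory, I. Mirkovi\'c, Intersection cohomology of Drinfeld's compactifications, Selecta Math. 8 (2002), 381--418.
\bibitem{BG} A. Braverman, D. Gaitsgory, Geometric Eisenstein series, Invent. Math. 150 (2002), 287--384.
\bibitem{Broer} B. Broer, Line bundles on the cotangent bundle of the flag variety, Invent. Math. 113 (1993), 1--20.
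\bibitem{CM} D. Collingwood, W. McGovern, Nilpotent orbits in semisimple Lie algebras, Van Nostrand Reinhold, 1993.
\bibitem{Deligne} P. Deligne, La conjecture de Weil II, Publ. Math. IH\'ES 52 (1980), 137--252.
\bibitem{DHO} M. De Martino, V. Heiermann, E. Opdam, On the unramified spherical automorphic spectrum, arXiv:1512.08566.
\bibitem{Gaitsgory} D. Gaitsgory, Construction of central elements in the affine Hecke algebra via nearby cycles, Invent. Math. 144 (2001), 253--280.
\bibitem{GLR} D. Gaitsgory, V. Lafforgue, S. Raskin, The unramified Arthur--Ramanujan conjecture, arXiv:2612.29494.
\bibitem{GRas} D. Gaitsgory, S. Raskin, Geometric Langlands in positive characteristic from characteristic zero, arXiv:2508.02237.
\bibitem{GR} V. Ginzburg, S. Riche, Differential operators on $G/U$ and the affine Grassmannian, J. Inst. Math. Jussieu 14 (2015), 493--575.
\bibitem{Harder} G. Harder, Chevalley groups over function fields and automorphic forms, Ann. of Math. 100 (1974), 249--306.
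\bibitem{Hegde} D. G. Hegde, A simple construction of the automorphic residual spectrum, arXiv:2608.19129.
\bibitem{Hesselink} W. Hesselink, Characters of the nullcone, Math. Ann. 252 (1980), 179--182.
\bibitem{KO} D. Kazhdan, A. Okounkov, On the unramified Eisenstein spectrum, arXiv:2203.03486.
\bibitem{VL} V. Lafforgue, Quelques calculs reli\'es \`a la correspondance de Langlands g\'eom\'etrique pour $\mathbb P^1$, notes, 2009.
\bibitem{LL} V. Lafforgue, S. Lysenko, Geometrizing the minimal representations of even orthogonal groups, Represent. Theory 17 (2013), 263--325.
\bibitem{Langlands} R. P. Langlands, On the functional equations satisfied by Eisenstein series, Lecture Notes in Math. 544, Springer, 1976.
\bibitem{Lurie} J. Lurie, Higher Algebra, 2017.
\bibitem{Macdonald} I. G. Macdonald, The Poincar\'e series of a Coxeter group, Math. Ann. 199 (1972), 161--174.
\bibitem{MW} C. M{\oe}glin, J.-L. Waldspurger, Spectral decomposition and Eisenstein series, Cambridge University Press, 1995.
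\bibitem{Raskin} S. Raskin, An arithmetic application of geometric Langlands, preprint.
\bibitem{Ye} L. Ye, Faisceau automorphe unipotent pour $\mathrm G_2$, nombres de Franel, et stratification de Thom-Boardman, arXiv:2002.00608.
\end{thebibliography}
\end{document}
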